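\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\View}{\operatorname{View}}
\newcommand{\key}{\operatorname{key}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\up}{\operatorname{up}}

\begin{document}

\title{\textbf{On the Deterministic Probe Complexity of\\ Sinkless Orientation and Coloring}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A local computation algorithm (LCA) answers queries about one fixed solution of a graph problem, reading little of the graph and keeping nothing between queries. We study how much deterministic LCAs lose against randomized ones.

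Our main result is a deterministic LCA for \emph{sinkless orientation} that uses $2^{O(\sqrt{\log n})}$ probes on every $n$-vertex graph. To our knowledge, no $o(n)$ bound was known, even for $3$-regular graphs. The same bound follows for degree splitting, and for $\Delta$-coloring bounded degree graphs as in Brooks' theorem. The algorithms work in the VOLUME model of Rosenbaum and Suomela. Hence sinkless orientation and $\Delta$-coloring both have deterministic volume complexity strictly between $\log^* n$ and $n$.

On the negative side, deterministic weak $2$-coloring of $d$-regular graphs requires $d/2$ weak probes for all $d$ up to $\Omega(n^{1/7})$. This proves the separation between deterministic and randomized LCAs that Feige, Patt-Shamir and Vardi conjectured for that problem.
\end{abstract}

\section{Introduction}

A \emph{local computation algorithm} (LCA)~\cite{RTVX} gives access to the solution of a problem whose input is too large to read. Asked for the color of one vertex, or the direction of one edge, it probes a few adjacency lists and replies. Queries are handled separately, and yet the replies must form a legal solution. We follow Feige, Patt-Shamir and Vardi~\cite{FPV} in calling a probe \emph{weak} (WP) if it returns one entry of an adjacency list, and \emph{strong} (SP) if it returns the whole list.

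A question raised in~\cite{FPV} is whether randomness saves probes. On bounded degree graphs it is not needed for greedy problems, such as maximal independent set and $(\Delta+1)$-coloring, where $O(\log^* n)$ deterministic probes suffice~\cite{EMR}. The basic problem beyond these is \emph{sinkless orientation}~\cite{BFH}: direct the edges so that every vertex of degree at least $3$ has an outgoing edge. It is a standard source of lower bounds for $\Delta$-coloring and the Lov\'asz Local Lemma, and a standard subroutine for splitting problems.

Rosenbaum and Suomela~\cite{RS} asked for the probe complexity of sinkless orientation. Brandt, Grunau and Rozho\v{n}~\cite{BGR} showed that with randomness the answer is $\Theta(\log n)$ (for a sufficiently large constant degree). The deterministic case remained open. The usual deterministic algorithm finds a nearby cycle or low degree vertex and directs edges toward it. One of these exists within distance $O(\log n)$, but an adversary can answer $\Omega(n)$ probes without revealing either. Can one orient the edges without finding them?

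A broader question from~\cite{RS} is whether \emph{any} locally checkable problem has deterministic volume complexity between $\omega(\log^* n)$ and $o(n)$; see also~\cite[Problem 3.4]{Roz} and~\cite{Peng}. If IDs may come from an exponential range, then no such problem exists~\cite{RS,BGR}.

\subsection{Our Contributions}

In Sections~\ref{sec:ports} and~\ref{sec:so} we show that sinkless orientation has subpolynomial deterministic probe complexity, whatever the degrees are.

\begin{theorem}\label{thm:so}
Sinkless orientation of arbitrary graphs has a deterministic WP LCA with probe complexity $2^{O(\sqrt{\log n})}$.
\end{theorem}

In Section~\ref{sec:split} we extend this to orientations that are nearly balanced at every vertex.

\begin{theorem}\label{thm:split}
Fix $\eps>0$. A deterministic SP LCA with probe complexity $2^{O(\sqrt{\log n})}$ orients any graph so that the in-degree and out-degree of each vertex $v$ differ by at most $\eps d_v+5$.
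\end{theorem}

In Section~\ref{sec:brooks} we obtain a local version of Brooks' theorem.

\begin{theorem}\label{thm:brooks}
Fix $\Delta\ge3$. A deterministic WP LCA with probe complexity $2^{O(\sqrt{\log n})}$ properly $\Delta$-colors any graph of maximum degree at most $\Delta$ that contains no $K_{\Delta+1}$.
\end{theorem}

These algorithms probe only vertices that they have already seen, and they allow IDs from any polynomial range. They are therefore VOLUME algorithms in the sense of~\cite{RS}. In that model, sinkless orientation and $\Delta$-coloring need $\Omega(\log n)$ deterministic probes, by the distributed lower bounds of~\cite{BFH,CKP}. So both problems lie in the range that~\cite{RS} asked about.

In Section~\ref{sec:weak} we turn to weak $2$-coloring. Feige et al.~\cite{FPV} solve it deterministically with $\log^* n+2d_v+O(1)$ weak probes, and with $O(\log^2 n/\log\log n)$ weak probes using randomness. They prove a deterministic lower bound of $d/2$ for degrees $d=O(\log n/\log\log n)$, and conjecture that it persists for larger degrees, which would separate the two models. We prove it for polynomially large degrees.

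\begin{theorem}\label{thm:weak}
There is a constant $C$ such that if $n\ge Cd^7$ and $nd$ is even, then every deterministic WP LCA for weak $2$-coloring of $d$-regular $n$-vertex graphs needs at least $d/2$ probes.
\end{theorem}

Thus randomness reduces the cost of weak $2$-coloring from $\Omega(n^{1/7})$ to polylogarithmic.

\subsection{Overview of our Techniques}

We view sinkless orientation as a competition in which each vertex must take one of its edges. Suppose first that degrees are enormous, so that a port number can hold a long message. A vertex works in rounds. In each round it tries the ports whose numbers spell out its own history, and it stops when it wins an edge. When it loses an edge, it reads the port number at the other end and accepts it as the history of that neighbor, \emph{without checking}. Since nothing is checked, there is no recursion, and many rounds of communication are simulated with few probes.

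A false message is useful to the vertex that reads it. If the port number is not the true history of the neighbor, then the neighbor never tries that port, and the edge is available. So a vertex that loses in every round needs to locate only one unused edge in the tree of vertices that it heard from. It can then reverse the path leading there.

The messages are designed to locate such an edge. The tree has far more leaves than there are IDs, and the messages run a protocol that points to two leaves claiming the same ID. IDs are distinct, so one of the two paths contains an unused edge. The protocol treats an ID as $k\approx\sqrt{\log n}$ digits of $k$ bits. It reads $2^{O(k)}$ messages per round, and each further digit doubles the number of rounds. This is the source of the bound $2^{O(\sqrt{\log n})}$.

It remains to create the enormous degrees. We contract binomial trees, which are never explored in full, to pass from degree $d+2$ to degree $2^d$ at a cost of a factor $O(d^3)$.

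Theorems~\ref{thm:split} and~\ref{thm:brooks} follow by composing a constant number of such competitions. For Theorem~\ref{thm:weak} we attach gadgets to a new vertex inductively, as in~\cite{FPV}. Our invariant is that the color of a vertex can be flipped by $i$ disjoint changes to the input. It is witnessed by $i+1$ runs of the algorithm, so after each step we can discard whatever those runs do not read. This keeps the gadgets of polynomial size.

\subsection{Related Work}

Simulating a distributed algorithm~\cite{PR} costs a number of probes exponential in its running time. This gives nothing sublinear for sinkless orientation, whose deterministic round complexity is $\Theta(\log n)$~\cite{BFH,CKP,GS}. Linear deterministic VOLUME lower bounds are known for several problems in~\cite{RS}, and for $c$-coloring trees whose degree is a sufficiently large polynomial in $c$~\cite{BGR}. Peng~\cite{Peng} constructs problems with many intermediate \emph{randomized} complexities. For maximal independent set, Ghaffari~\cite{Gha} gives a randomized LCA with $\mathrm{poly}(\Delta)\log n$ probes.

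Several of our reductions adapt distributed ones. Ghaffari and Su~\cite{GS} contract clusters to raise the degree in sinkless orientation. The splicing argument in Section~\ref{sec:split} is due to Ghaffari et al.~\cite{GHKMSU}. Section~\ref{sec:brooks} uses degree-choosable subgraphs and equally colored pairs of neighbors, as in~\cite{GHKM}. It is close in spirit to the reduction of Bourreau, Brandt and Nolin~\cite{BBN} from $\Delta$-coloring to maximal independent set and hypergraph sinkless orientation. Binomial trees are familiar from~\cite{Vui}. Weak coloring comes from~\cite{NS}, and the invariant in our lower bound is a form of Nisan's block sensitivity~\cite{Nis}.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and take logarithms to base $2$. The input is a simple graph $G$ on the vertex set $[n]$, and $d_v$ is the degree of $v$. The \emph{$r$-ball} around a vertex consists of the vertices at distance at most $r$ from it.

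\paragraph{LCAs.}
As in~\cite{FPV}, the graph is stored in an array. Cell $(v,0)$ holds $d_v$, and cell $(v,j)$ holds the $j$th neighbor of $v$. A weak probe reads a cell, and a strong probe reads a row. A deterministic LCA knows $n$, has no preprocessing, and has no memory between queries. Its \emph{probe complexity} is the maximum number of probes over all inputs and queries.

When one LCA runs on the output of another, their probe complexities multiply. So the bound $2^{O(\sqrt{\log n})}$ survives a constant number of compositions. Choices that we leave unspecified in an algorithm are made by a fixed rule, such as the order of IDs, so that all queries agree on them.

\begin{lemma}[\cite{EMR}]\label{lem:emr}
In a graph of constant maximum degree whose vertices have distinct $\ell$-bit names, a maximal independent set and a proper coloring with $O(1)$ colors can be computed by deterministic LCAs with $O(\log^*\ell)$ probes, all to vertices already seen.
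\end{lemma}

An \emph{$r$-clustering} of a graph $H$ partitions its vertices into clusters. Each cluster contains the $r$-ball around its center, and has a spanning tree of depth at most $2r$ rooted there. To get one, take a maximal independent set of the power $H^{2r}$ as the centers, and assign each vertex to the nearest center, preferring smaller names. For constant $r$ and constant degree, Lemma~\ref{lem:emr} does this with $O(\log^*\ell)$ probes.

\paragraph{Graph Problems.}
In an orientation problem the query is an edge, and the reply is its direction. An orientation is \emph{sinkless} if every vertex of degree at least $3$ has an outgoing edge. In a coloring problem the query is a vertex. A coloring is \emph{proper} if adjacent vertices have different colors, and \emph{weak} if every non-isolated vertex differs from at least one neighbor.

\section{Port Systems}\label{sec:ports}

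All our algorithms rest on the following abstract problem.

\begin{definition}[Port system]
A \emph{port system} consists of a finite set of \emph{nodes} with distinct $\ell$-bit names, an index set $I$, and a matching on the \emph{ports}, which are the pairs $(v,i)$ of a node and an index. Its \emph{degree} is $|I|$. Matched ports are \emph{mates}, and unmatched ports are \emph{free}. A \emph{selection} picks one port of every node so that no two picked ports are mates.
\end{definition}

Two ports of the same node may be mates. A \emph{lookup} takes a port and returns its mate, or reports that it is free. Let $P(d)$ be the least worst-case number of lookups with which a deterministic algorithm, given a node of a system of degree $d$, finds that node's port in one fixed selection. Lookups are allowed only at nodes already seen. The function $P$ is nonincreasing, since surplus ports can be ignored. We assume $\ell\ge2$, and in Section~\ref{sec:so} we prove the following.

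\begin{theorem}\label{thm:ports}
$P(3)\le 2^{O(\sqrt{\ell})}$.
\end{theorem}

We build selections by repairing partial ones. Suppose that some nodes have a \emph{default} port, and that no two defaults are mates. The other nodes are called \emph{roots}.

\begin{definition}[Chain]
A \emph{chain} is a sequence of non-default ports $p_0,\dots,p_r$, of nodes $v_0,\dots,v_r$, such that $v_0$ is a root and, for $m<r$, the mate of $p_m$ is the default of $v_{m+1}$.
\end{definition}

A chain can be traced backwards. If $v_m$ is a root then $m=0$, and otherwise $p_{m-1}$ is the mate of the default of $v_m$. We call this \emph{climbing} from $v_m$. It shows that a chain is determined by its last port, that its nodes are distinct, and that chains from different roots share no node.

\begin{lemma}\label{lem:repair}
Choose one chain from each root. Suppose that no last port of a chosen chain is the mate of a default or of another such last port. Let the nodes on chosen chains pick their ports on those chains, and let all other nodes pick their defaults. The result is a selection.
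\end{lemma}

\begin{proof}
Suppose that two picked ports are mates. If one of them is on a chosen chain and is not last, then the other is the default of the next node on that chain. But that node does not pick its default. So each of the two is a default or a last port, which the assumptions exclude.
\end{proof}

\section{Sinkless Orientation}\label{sec:so}

Let $k=\lceil\sqrt\ell\,\rceil$ and $B=R=2^k$. Here $B$ is a branching factor and $R$ is a number of rounds. Since $B^k\ge2^\ell$, we regard a name as a word of $k$ digits from $[B]$.

\subsection{Finding a Repeated Name}\label{sec:labels}

Consider a complete $B$-ary tree of height at most $R$. We call its vertices \emph{positions} and its highest position the \emph{top}. Leaves have height $0$. For $1\le h\le R$, let $\nu(h)$ be the largest $j$ such that $2^j$ divides $h$, and let $\nu(0)=k$.

\begin{definition}[Label]
A \emph{label of height $0$} is a word in $[B]^k$. A \emph{label of height $h\ge1$} consists of a pair $(\pi_j,S_j)$ for each $j=0,\dots,\nu(h)$. Here $\pi_j\in[B]^j$, and $S_j$ is a set of exactly $B$ descendants at distance $2^j$, given by their relative addresses in $[B]^{2^j}$. The \emph{key} of a label is the label itself if $h=0$, and is $\pi_{\nu(h)}$ otherwise.
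\end{definition}

A label takes $O(kBR)$ bits, and a key at height $h$ has $\nu(h)$ digits. We write $\pi_j(z)$, $S_j(z)$ and $\key(z)$ for the parts of the label at a position $z$.

\paragraph{The labeling rule.}
Let $z$ have height $h\ge1$, and let its proper descendants carry \emph{arbitrary} labels of their respective heights. The rule computes a label for $z$. It takes $\pi_0$ to be the empty word and $S_0$ to be the children of $z$. For $j=0,\dots,\nu(h)-1$ it continues as follows.
\begin{enumerate}
\item Each $y\in S_j$ has height $h-2^j$, and $\nu(h-2^j)=j$. Let $U$ be the union of the sets $S_j(y)$ over $y\in S_j$. These sets lie in disjoint subtrees, so $|U|=B^2$.
\item The positions in $U$ have height $h-2^{j+1}$, so their keys have at least $j+1$ digits. Let $c$ be the least digit that occurs in place $j+1$ of the keys of at least $B$ of these positions. Let $S_{j+1}$ consist of the first $B$ such positions, and let $\pi_{j+1}$ be $\pi_j$ followed by $c$.
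\end{enumerate}
The rule reads $O(kB^2)$ labels. In a labeled tree, we call a position of positive height \emph{correct} if its label is the one that the rule computes for it.

\begin{lemma}\label{lem:prefix}
Let $w\in S_j(z)$. If all positions on the path from $z$ to $w$, other than $w$, are correct, then $\key(w)$ begins with $\pi_j(z)$.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. Let $w\in S_{j+1}(z)$. As $z$ is correct, $w\in S_j(y)$ for some $y\in S_j(z)$. By induction $\key(y)$ begins with $\pi_j(z)$. But $\key(y)=\pi_j(y)$ has exactly $j$ digits, so $\pi_j(y)=\pi_j(z)$. By induction again, $\key(w)$ begins with this word. Its next digit is the last digit of $\pi_{j+1}(z)$, because $z$ is correct.
\end{proof}

The lemma assumes nothing about positions off the path. This is what makes verification cheap.

\subsection{Systems of Very High Degree}

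\begin{lemma}\label{lem:high}
For some $D=O(kBR^2)$ we have $P(2^D)=O(kB^2R^3)$.
\end{lemma}

We use the indices $(\lambda_0,\dots,\lambda_t;i)$, where $0\le t<R$, each $\lambda_h$ is a label of height $h$, and $i\in[B]$. There are at most $2^D$ of them, for some $D=O(kBR^2)$. We call $t$ the \emph{level} of a port with such an index. Order all ports by level, then by the name of their node, and then by index. A port is \emph{lost} if it has a larger mate, and is \emph{won} otherwise. Of two mates exactly one is won, and the mate of a lost port has at least its level.

\begin{definition}[View]
Let $u$ be a node, let $1\le h\le R$, and let $\lambda_0,\dots,\lambda_{h-1}$ be labels of heights $0,\dots,h-1$. Then $\View(u;\lambda_0,\dots,\lambda_{h-1})$ is the complete $B$-ary tree of height $h$ with the following labels below its top. For $i\in[B]$, look up the port of $u$ with index $(\lambda_0,\dots,\lambda_{h-1};i)$.
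\begin{itemize}
\item Suppose its mate is a port of $u'$ with index $(\mu_0,\dots,\mu_t;i')$, where $t\ge h-1$. Then the $i$th child has label $\mu_{h-1}$, and if $h>1$, the labels below it are those of $\View(u';\mu_0,\dots,\mu_{h-2})$.
\item Otherwise the $i$th subtree is filled with fixed labels of the appropriate heights.
\end{itemize}
\end{definition}

Any label in a view can be read with at most $R$ lookups, by walking down from the top. Algorithm~\ref{alg:default} uses views to define the defaults.

\begin{algorithm}[h]
\caption{\textsc{Default Port}}\label{alg:default}
\KwIn{a node $v$}
$L_0(v)\gets$ the name of $v$\;
\For{$t=0,\dots,R-1$}{
  Look up the ports of $v$ with indices $(L_0(v),\dots,L_t(v);i)$, for $i\in[B]$\;
  \If{one of them is won}{\Return the first such port as the default of $v$\;}
  $L_{t+1}(v)\gets$ the label that the rule gives to the top of $\View(v;L_0(v),\dots,L_t(v))$\;
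}
\Return ``$v$ is a root''\;
\end{algorithm}

The algorithm is not recursive, and it makes $O(kB^2R^2)$ lookups. Defaults are won, so no two of them are mates.

\begin{claim}\label{claim:hole}
Given a root $x$, we can find a chain from $x$ with at most $R$ ports, whose last port is lost and is not the mate of a default. This takes $O(R)$ runs of Algorithm~\ref{alg:default} and $O(R)$ further lookups.
\end{claim}

\begin{proof}
Take $\View(x;L_0(x),\dots,L_{R-1}(x))$, and give its top $z$ the label $L_R(x)$. Walk down to a leaf $w$. Let $p_0,p_1,\dots$ be the ports looked up along the way. Put $v_0=x$, and let $v_{m+1}$ be the node of the mate of $p_m$. We first show that if the mates of $p_0,\dots,p_{m-1}$ are all defaults, then:
\begin{enumerate}
\item[(a)] the position at depth $m$ on the walk has label $L_{R-m}(v_m)$;
\item[(b)] if $m<R$, the tree below it is $\View(v_m;L_0(v_m),\dots,L_{R-m-1}(v_m))$, and $p_m$ is lost.
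\end{enumerate}
For $m=0$ this holds because $x$ is a root. Assume it for some $m<R$, and let the mate of $p_m$ be the default of $u=v_{m+1}$. The port $p_m$ is lost and has level $R-m-1$, so its mate has level $t\ge R-m-1$. Being a default, the mate has an index of the form $(L_0(u),\dots,L_t(u);i)$. The definition of a view now gives (a) and the first part of (b) for $m+1$. If $m+1<R$, then $p_{m+1}$ is one of the ports that $u$ examined in round $R-m-2$. Since $u$ went on to round $t$, that port is lost.

Call the walk \emph{sound} if the mates of $p_0,\dots,p_{R-1}$ are all defaults. If it is not sound, stop at the first $p_m$ whose mate is not a default. By (b) the ports $p_0,\dots,p_m$ are lost, so they form the required chain.

Since $\nu(R)=k$ and $B\ge2$, the set $S_k(z)$ contains two distinct leaves $w$ and $w'$. We test both walks by running Algorithm~\ref{alg:default} on their nodes. Suppose that both are sound. By (a) and (b), all positions above the leaves on these walks are correct. By Lemma~\ref{lem:prefix}, both leaves have the label $\pi_k(z)$. By (a), these labels are the names of the nodes at which the walks end, so the walks end at the same node. Climbing from it shows that they use the same ports. The last coordinates of the indices of these ports spell the address of the leaf, so $w=w'$, a contradiction.
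\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:high}]
For each root choose the chain of Claim~\ref{claim:hole}. The last ports are lost, so no two are mates, and none is the mate of a default. Lemma~\ref{lem:repair} gives a selection.

On a query $v$, climb from $v$ for at most $R-1$ steps, stopping if a default is free. If a root is reached, compute its chain, and if $v$ is on it, return the port of $v$ on that chain. In all other cases $v$ is on no chosen chain, and we return its default. The cost is that of $O(R)$ runs of Algorithm~\ref{alg:default}.
\end{proof}

\subsection{Increasing the Degree}

\begin{lemma}\label{lem:amp}
For every $d\ge1$ we have $P(d+2)\le O(d^3)\cdot(P(2^d)+1)$.
\end{lemma}

\begin{proof}
Let the indices be $0,1,\dots,d+1$. Call the ports of index $0$ \emph{outer} and the others \emph{inner}. A system is \emph{separated} if no outer port is the mate of an inner port.

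\medskip\noindent\textbf{Step 1: separation.}
An inner port is \emph{bad} if its mate is outer. A node with at least two bad ports is a \emph{link}, and its first two bad ports are its \emph{arms}. Form a new system on the nodes that are not links. Each keeps its outer port and $d$ inner ports that are not bad, renumbered $1,\dots,d$. Two kept ports are mates if they were mates before, or if they were the mates of the two arms of one link. This is a matching, and the new system is separated. A lookup in it costs $O(d)$ lookups in the old one.

Given a selection for the new system, let each link pick an arm whose mate is not picked by a non-link. Such an arm exists: if the mates of both arms belong to non-links, they are mates in the new system and are not both picked. Two links cannot conflict, since arms are inner and their mates are outer. So we obtain a selection for the old system. A query to it costs $O(d)$ lookups and at most two queries to the new selection.

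\medskip\noindent\textbf{Step 2: binomial trees.}
Now take a separated system with indices $0,\dots,d$. Order the inner ports by index and then by name. An inner port is lost if it has a larger mate, and won otherwise. The default of a node is its won inner port of least index, and a node with no won inner port is a root.

For a root $x$ and a set $A=\{a_0>a_1>\dots>a_{s-1}\}\subseteq[d]$, define a sequence $C(x,A)$ of ports as follows. Start at $v_0=x$. For $m=0,\dots,s-1$, let $p_m=(v_m,a_m)$. If the mate of $p_m$ is a default, let $v_{m+1}$ be its node and continue. Otherwise stop, and call the sequence \emph{cut}. If it is never cut, append the outer port $p_s=(v_s,0)$, and call it \emph{full}.

Every inner port in $C(x,A)$ is lost. This holds for $p_0$ because $x$ is a root. If $p_m$ is lost and its mate is the default of $v_{m+1}$, then that default has index at least $a_m>a_{m+1}$, so $(v_{m+1},a_{m+1})$ is lost too. Hence $C(x,A)$ is a chain.

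Form a system of degree $2^d$ whose nodes are the roots and whose indices are the subsets of $[d]$. Make $(x,A)$ and $(x',A')$ mates if both chains are full and their last ports are mates. The last port of a full chain determines the chain, and thus determines $x$ and $A$. So this is a matching.

To look up $(x,A)$, compute its chain. If it is full and its last port has a mate $(u,0)$, climb from $u$ for at most $d$ steps. If we reach a root $x'$, and the ports through which we arrive have increasing indices, then these indices form the required set $A'$. In every other case $(x,A)$ is free. This takes $O(d^2)$ lookups.

Given a selection for the system of degree $2^d$, choose the chain $C(x,A)$ for each picked port $(x,A)$. We check the condition of Lemma~\ref{lem:repair}. The mate of the last port of a cut chain is not a default. It is also a won inner port, so it is not a last port. The mate of the last port of a full chain, if there is one, is outer, so it is not a default. It is not the last port of another chosen chain either, because the two picked ports would then be mates. So Lemma~\ref{lem:repair} gives a selection. To answer a query, climb for at most $d$ steps, and if a root is reached, ask for its picked port and compute its chain.

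Step 2 costs $O(d^2)\cdot(P(2^d)+1)$ lookups, and Step 1 multiplies this by $O(d)$.
\end{proof}

Lemma~\ref{lem:amp} increases the degree only from $5$ upward, so one more reduction is needed.

\begin{lemma}\label{lem:five}
$P(3)\le O(\log^*\ell)\cdot(P(5)+1)$.
\end{lemma}

\begin{proof}
Join two distinct nodes by an edge if they have ports that are mates, and take a $1$-clustering of this graph. Realize each edge of each cluster's spanning tree by one pair of mates. A cluster with $m$ nodes has $3m-2(m-1)=m+2$ other ports, which we call \emph{spare}. It suffices to choose one spare port in each cluster so that no two are mates. The node of that port picks it, and every other node picks the tree port leading toward that node.

If $m\le2$, the center has a spare port. The cluster contains all neighbors of the center, so this port is free or has its mate in the same cluster. It can be chosen without any conflict. The clusters with $m\ge3$, each named by its center and given five of its spare ports, form a system of degree $5$. A lookup in it costs $O(\log^*\ell)$ lookups in the original system.
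\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorem~\ref{thm:ports}]
Let $d_0=D\ge3$ be as in Lemma~\ref{lem:high}, and put $d_{m+1}=\lceil\log(d_m+2)\rceil$ until the value $3$ is reached. There are $O(\log^* D)$ terms, and all but the first are $O(\log D)$. Since $2^{d_{m+1}}\ge d_m+2$, Lemma~\ref{lem:amp} and monotonicity give
\[
P(5)+1\;\le\;(P(2^D)+1)\prod_m O(d_m^3)\;\le\;(P(2^D)+1)\,D^{O(1)}\;=\;2^{O(k)}.
\]
Lemma~\ref{lem:five} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:so}]
Take the vertices of degree at least $3$ as nodes, and their first three cells as ports. Let $(v,i)$ and $(u,j)$ be mates if cell $(v,i)$ holds $u$ and cell $(u,j)$ holds $v$. A lookup costs at most five weak probes. Apply Theorem~\ref{thm:ports} with $\ell=O(\log n)$. No edge is picked from both ends. Direct each picked edge away from the vertex that picked it, and direct the remaining edges toward the larger ID.
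\end{proof}

\section{Degree Splitting}\label{sec:split}

We use the splicing method of~\cite{GHKMSU}.

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Let $g=\lceil5/\eps\rceil$. Split each vertex $v$ into $\lceil d_v/g\rceil$ copies, each taking at most $g$ consecutive edges of its list. Strong probes reveal the place of an edge in both lists, so the resulting graph can be probed at constant cost. We transform it in steps, allowing loops and parallel edges. An end of an edge keeps the name of its original cell throughout.

In one step, a vertex of degree $a$ forms $\lfloor a/6\rfloor$ disjoint groups of six ends, and divides each group into two triples. The triples are the nodes of a port system of degree $3$, in which two ends are mates if they belong to the same edge. Compute a selection by Theorem~\ref{thm:ports}. Each group \emph{splices} its two picked ends: at a vertex $v$, it replaces the two edges $uv$ and $vw$ by one edge $uw$. No edge has both ends picked, so the splices involve disjoint pairs of edges.

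A step changes the degree $a$ to $a-2\lfloor a/6\rfloor\le5+\frac23(a-5)$. After $O(\log g)$ steps all degrees are at most $5$. Orient the final edges arbitrarily. Each represents a trail of original edges, which we direct along it. A splice contributes one incoming and one outgoing edge, so the imbalance at $v$ is at most $5\lceil d_v/g\rceil\le\eps d_v+5$.

Each step is an LCA with probe complexity $2^{O(\sqrt{\log n})}$ on the output of the preceding one, and the number of steps is constant. A query follows its edge through all the steps.
\end{proof}

\section{\texorpdfstring{$\Delta$}{Delta}-Coloring}\label{sec:brooks}

In this section $G$ is as in Theorem~\ref{thm:brooks}, and constants may depend on $\Delta$. We use Theorem~\ref{thm:ports} in the following form.

\begin{lemma}\label{lem:trans}
For every $c$ there is a $K$ with the following property. Let $H$ be a graph of maximum degree at most $c$ with $O(\log n)$-bit names. Suppose that we are given disjoint vertex sets of size $K$, and can list the set containing a given vertex. Then a deterministic LCA with $2^{O(\sqrt{\log n})}$ probes chooses one vertex from each set so that no two chosen vertices are adjacent.
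\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:emr} to the line graph, to partition the edges into $a=a(c)$ matchings. Let $K=3^a$. For each matching in turn, divide the surviving vertices of each set into triples. Regard the triples as nodes and their vertices as ports, with mates given by the matching. Let only the ports of a selection survive. After $a$ steps each set has one survivor, and no edge joins two survivors.
\end{proof}

A \emph{Gallai tree} is a connected graph in which every block is a clique or an odd cycle.

\begin{theorem}[\cite{Bor,ERT}]\label{thm:ert}
Give each vertex of a connected graph a list of at least as many colors as its degree. If the graph is not a Gallai tree, or if some list is longer than the degree, then the graph has a proper coloring from the lists.
\end{theorem}

Call a vertex set $X$ \emph{tight} if $G[X]$ is a Gallai tree and every vertex of $X$ has degree $\Delta$ in $G$. Connected subsets of tight sets are tight.

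\begin{lemma}\label{lem:tight}
Let $X$ be tight.
\begin{enumerate}
\item If $X$ contains an $r$-ball of $G$, then $|X|\ge2^{\lfloor r/2\rfloor}$.
\item If $X$ contains a $3$-ball of $G$ and $y\in X$, then there are distinct nonadjacent $a,b\in X\setminus\{y\}$ such that the component of $y$ in $G[X]-\{a,b\}$ contains a common neighbor of $a$ and $b$, and every other component has an edge leaving $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Root the block structure of $G[X]$ at $y$ (at any vertex, for part 1). For $v\ne y$, its \emph{home} is the block containing $v$ that is nearest to $y$, and $\up(v)$ is the vertex of that block nearest to $y$. Say that $v$ is \emph{below} $\up(v)$, $\up(\up(v))$, and so on. A \emph{child} of $v$ is a neighbor $w\in X$ with $\up(w)=v$. Call $v$ \emph{interior} if all its $\Delta$ neighbors are in $X$.

The neighbors of $v$ in $X$ are its children and its neighbors in its home. There are at most $\Delta-1$ of the latter, as $\Delta\ge3$ and $G$ has no $K_{\Delta+1}$. So every interior vertex has a child. If it has only one child, then the home of that child is a single edge, and the child, if interior, has $\Delta-1\ge2$ children. Starting from the center of the ball, the number of descendants therefore at least doubles every two generations, for $r$ generations. This proves part 1.

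For part 2, let $z_0$ be the center of the ball, and let $z_1,z_2,z_3$ be successive children. Let $a$ be a neighbor of $z_1$ other than $z_0$ and $z_2$. If $a$ is not adjacent to $z_2$, put $(u,t,b)=(z_0,z_1,z_2)$. Otherwise $a$ lies in the home of $z_2$, so it is neither equal nor adjacent to $z_3$, and we put $(u,t,b)=(z_1,z_2,z_3)$. In both cases $t$ is a child of $u$, and $a,b$ are nonadjacent neighbors of $t$ different from $u$. Thus $\up(a),\up(b)\in\{u,t\}$.

A shortest path in $G[X]$ from $y$ to $u$, followed by $t$, avoids $a$ and $b$, since they are below $u$. So $t$ is in the component of $y$. This path also contains every vertex that $a$ or $b$ is below. Hence, starting from a vertex in another component and repeatedly moving to a child, we never meet $a$ or $b$. We end at a childless vertex of that component, which has an edge leaving $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brooks}]
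We construct an independent set $J$, and a partition of the other vertices into connected \emph{pieces} of constant size. Every piece will be \emph{good}: it is not tight, or it contains a vertex with two neighbors in $J$. Adding vertices to a good piece, while keeping it connected, leaves it good.

Take a $3$-clustering of $G$, and let $s$ be a constant bound on the size of its clusters. Let $H$ be the adjacency graph of the clusters. It has constant maximum degree, for which Lemma~\ref{lem:trans} gives a constant $K$. Choose $r$ with $2^{\lfloor r/2\rfloor}\ge s(2r+1)K$, and take an $r$-clustering of $H$. We call its parts \emph{regions}, and also view them as vertex sets of $G$. Each region is connected and contains an $r$-ball of $G$.

By Lemma~\ref{lem:tight}, a tight region has at least $(2r+1)K$ clusters. Its spanning tree in $H$ has depth at most $2r$, so it has at least $K$ leaves. Use Lemma~\ref{lem:trans} to choose one leaf cluster in each tight region, no two of them adjacent. In a chosen cluster $X$, take a vertex $y$ with an edge to the parent cluster, and take $a,b$ from Lemma~\ref{lem:tight}. Let $J$ consist of all these vertices $a,b$. It is independent.

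A region that is not tight becomes a piece. For a tight region, the piece consists of its unchosen clusters and the component of $y$ in $G[X]-\{a,b\}$. This set is connected and good. Every other component of $G[X]-\{a,b\}$ has an edge to another cluster. That cluster is not chosen, so it lies in a piece, and we add the component to that piece. The pieces remain connected, good, and of constant size.

Give $J$ the color $1$. Properly color the adjacency graph of the pieces by Lemma~\ref{lem:emr}, and process its color classes in order. When a piece is processed, give each of its vertices the list of colors in $[\Delta]$ not used by its colored neighbors. The list is at least as long as the degree of the vertex within the piece. It is longer if the vertex has degree below $\Delta$ in $G$, or has two neighbors in $J$. As the piece is good, Theorem~\ref{thm:ert} colors it.

The algorithm composes a constant number of constant-radius rules and applications of Lemmas~\ref{lem:emr} and~\ref{lem:trans}. So its probe complexity is $2^{O(\sqrt{\log n})}$.
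\end{proof}

\section{Lower Bound for Weak \texorpdfstring{$2$}{2}-Coloring}\label{sec:weak}

Suppose that a deterministic LCA $\A$ weakly colors every $d$-regular graph on $[n]$ with the colors $0,1$, using at most $q$ weak probes, where $2q+1\le d$. It may probe any cell, including cells of vertices that it has not seen. We assume that $n\ge Cd^7$ and that $nd$ is even.

Partition $[n]$ into $N=\lfloor n/2d\rfloor$ \emph{zones} of size $2d$, with the remainder added to the last zone. Put a $d$-regular graph on each zone, and let $T_0$ be the resulting $n\times d$ array of neighbors.

A \emph{table} is an $n\times d$ array over $[n]$ with distinct entries in each row, in which every cell $(v,j)$ is either \emph{original} (it agrees with $T_0$) or \emph{altered} (it holds a vertex outside the zone of $v$). A table need not describe a graph. We can still run $\A$ on it, answering degree probes with $d$, and taking the output to be $0$ if $\A$ does not return a color within $q$ probes. Let $\col(T,v)$ be the output on table $T$ and query $v$. Cell $(v,j)$ of $T$ \emph{touches} the zones of $v$ and $T(v,j)$.

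\begin{lemma}\label{lem:complete}
Let $S$ be a set of at most $d^2$ cells of a table $T$. If the simple graph $H$ formed by the edges $\{v,T(v,j)\}$, for $(v,j)\in S$, has maximum degree at most $d$, then some $d$-regular graph on $[n]$ has an array that agrees with $T$ on $S$.
\end{lemma}

\begin{proof}
The graph $H$ has at most $2d^2$ vertices. Add $2d-1$ disjoint copies of it. For a vertex of degree $a$ in $H$, join its $2d$ copies by a $(d-a)$-regular bipartite graph. The result is $d$-regular, and has an even number of vertices, at most $4d^3$. The remaining vertices can therefore carry another $d$-regular graph. Finally, order each adjacency list to agree with $S$.
\end{proof}

\begin{definition}[Gadget]
A \emph{gadget of order $i$} is a vertex $x$ with tables $T^0,\dots,T^i$ such that:
\begin{enumerate}
\item $\col(T^m,x)\ne\col(T^0,x)$ for $m\in[i]$;
\item the sets $D_m$ of cells on which $T^m$ differs from $T^0$, for $m\in[i]$, are pairwise disjoint;
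\item every cell that is altered in some $T^m$ is read in at least one of the $i+1$ runs on $x$.
\end{enumerate}
Its \emph{core} consists of the zone of $x$ and the zones touched by altered cells of its tables. Its \emph{reach} consists of the zone of $x$ and the zones touched, in any of its tables, by cells read in any of these runs.
\end{definition}

Given the first two conditions, we can enforce the third by \emph{trimming}: restore every cell that no run reads to its original value, in all the tables. The run on $T^0$ must read a cell of each $D_m$, so \emph{every gadget has order at most $q$}. Each cell takes at most two values in a gadget, so the reach has at most $s=1+3q(q+1)$ zones. The reach contains the core.

A family of gadgets is \emph{compatible} if the reach of each is disjoint from the core of every other.

\begin{lemma}\label{lem:attach}
Take a compatible family, and choose one table from each gadget. Let $u_1,\dots,u_d$ be the vertices of $d$ distinct gadgets, and let $x,x'$ lie in two different zones outside all the reaches. Obtain a table $T$ from $T_0$ by copying the altered cells of the chosen tables, setting row $x$ to $(u_1,\dots,u_d)$, and replacing every entry $x$ by $x'$. If each $u_j$ has color $c$ in its chosen table, then $\col(T,x)=1-c$.
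\end{lemma}

\begin{proof}
On the rows in the reach of a gadget, $T$ agrees with the chosen table. So the run on each $u_j$ is unchanged in $T$. Let $S$ consist of row $x$ and the cells read in $T$ by the runs on $x,u_1,\dots,u_d$. Then $|S|\le d+(d+1)q\le d^2$. We check the degree condition of Lemma~\ref{lem:complete}.

No entry equals $x$, so $x$ has exactly the neighbors $u_1,\dots,u_d$. Next, let $v\ne x$ lie in a core or in the zone of $x$ or $x'$. By compatibility and the choice of $x$ and $x'$, at most one of the runs on $u_1,\dots,u_d$ reads cells touching the zone of $v$. Counting also the run on $x$, and one cell of row $x$, the degree of $v$ is at most $2q+1\le d$. The zones of all other vertices are touched only by original cells, so those vertices have degree at most $d$.

Hence all $d+1$ runs occur on one $d$-regular graph, in which every neighbor of $x$ has color $c$. As $\A$ is correct on this graph, $x$ has color $1-c$.
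\end{proof}

\begin{lemma}\label{lem:induct}
Let $M=(2s+1)(4d+4)s$. For every $i\ge0$ and every set $F$ of fewer than $N-iM$ zones, there is a gadget of order $i$ whose core avoids $F$.
\end{lemma}

\begin{proof}
For order $0$, take $T_0$ and any vertex in a zone outside $F$.

Assume the statement for $i$, and let $|F|<N-(i+1)M$. Apply it $(2s+1)(4d+4)$ times, each time also forbidding the earlier cores. We get gadgets of order $i$ whose cores are disjoint and avoid $F$. Each reach meets at most $s$ cores, so the graph of incompatible pairs has average degree at most $2s$. By Tur\'an's theorem, $4d+4$ of the gadgets are compatible. Among them, $2d+2$ give their vertices the same color $c$ in their tables $T^0$.

\medskip\noindent\textbf{The case $i=0$.}
All these gadgets use the table $T_0$. Take $u_1,\dots,u_d,x,x'$ to be the vertices of $d+2$ of them, and apply Lemma~\ref{lem:attach} to the first $d$. It gives a table $T$ with $\col(T,x)=1-c$, whereas $\col(T_0,x)=c$. Trimming gives a gadget of order $1$ whose core avoids $F$.

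\medskip\noindent\textbf{The case $i\ge1$.}
Keep $2d$ of the gadgets, with vertices $u_1,\dots,u_d,w_1,\dots,w_d$. Since $M\ge2ds+2$, we can take $x,x'$ in two zones outside $F$ and outside their reaches. For $\sigma\in\{0,\dots,i+1\}^d$, build a table $T(\sigma)$ as in Lemma~\ref{lem:attach}, with these choices:
\begin{itemize}
\item The gadget of $w_j$ always uses its table $T^1$, in which $w_j$ has color $1-c$.
\item If $\sigma_j\le i$, the gadget of $u_j$ uses its table $T^{\sigma_j}$, and cell $(x,j)$ holds $u_j$.
\item If $\sigma_j=i+1$, the gadget of $u_j$ uses its table $T^0$, and cell $(x,j)$ holds $w_j$.
\end{itemize}
By Lemma~\ref{lem:attach}, $x$ has color $1-c$ when $\sigma$ is all zero, and color $c$ when $\sigma$ has no zero. Among the vectors that give color $1-c$, take one with the fewest zeros. It has a coordinate $\sigma_j=0$, and changing that coordinate to any of $1,\dots,i+1$ flips the color of $x$.

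These $i+1$ changes affect the sets $D_1,\dots,D_i$ of the gadget of $u_j$ and the single cell $(x,j)$, which are pairwise disjoint. Trimming gives a gadget of order $i+1$. Its core lies within the $2d$ cores and the zones of $x$ and $x'$, so it avoids $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
We have $s=O(d^2)$, so $(q+1)M=O(d^6)$. This is less than $N$ if $C$ is large enough. Lemma~\ref{lem:induct} with $F=\emptyset$ then gives a gadget of order $q+1$, which is impossible. Hence $2q+1>d$, that is, $q\ge d/2$.
\end{proof}

\section{Discussion}

The deterministic probe complexity of sinkless orientation now lies between $\Omega(\log n)$ and $2^{O(\sqrt{\log n})}$, and we do not know which is closer to the truth. Outside Section~\ref{sec:labels}, our proof loses only polynomial factors. So a labeling rule that finds a repeated name with polylogarithmic height, branching, label size and number of reads would give a polylogarithmic LCA.

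Our method uses the fact that one unused edge is enough to repair a root. We know of no such property for general instances of the Lov\'asz Local Lemma, or for maximal independent set on graphs of polylogarithmic degree. We leave open whether these problems have deterministic LCAs with $n^{o(1)}$ probes, and whether Theorem~\ref{thm:weak} extends to degrees above $n^{1/7}$.

\begin{thebibliography}{99}

\bibitem{Bor} O.~V. Borodin. Criterion of chromaticity of a degree prescription (in Russian). In \emph{Abstracts of the IV All-Union Conference on Theoretical Cybernetics}, 1977.

\bibitem{BBN} Y.~Bourreau, S.~Brandt, and A.~Nolin. Faster distributed $\Delta$-coloring via a reduction to MIS. arXiv:2508.01762, 2025.

\bibitem{BFH} S.~Brandt, O.~Fischer, J.~Hirvonen, B.~Keller, T.~Lempi\"ainen, J.~Rybicki, J.~Suomela, and J.~Uitto. A lower bound for the distributed Lov\'asz local lemma. In \emph{STOC}, 2016.

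\bibitem{BGR} S.~Brandt, C.~Grunau, and V.~Rozho\v{n}. The randomized local computation complexity of the Lov\'asz local lemma. In \emph{PODC}, 2021. arXiv:2103.16251.

\bibitem{CKP} Y.-J. Chang, T.~Kopelowitz, and S.~Pettie. An exponential separation between randomized and deterministic complexity in the LOCAL model. \emph{SIAM J. Comput.}, 48(1), 2019.

\bibitem{ERT} P.~Erd\H{o}s, A.~L. Rubin, and H.~Taylor. Choosability in graphs. \emph{Congressus Numerantium}, 26, 1980.

\bibitem{EMR} G.~Even, M.~Medina, and D.~Ron. Best of two local models: Centralized local and distributed local algorithms. \emph{Information and Computation}, 262, 2018. arXiv:1402.3796.

\bibitem{FPV} U.~Feige, B.~Patt-Shamir, and S.~Vardi. On the probe complexity of local computation algorithms. arXiv:1703.07734, 2017. Also in \emph{ICALP}, 2018.

\bibitem{Gha} M.~Ghaffari. Local computation of maximal independent set. In \emph{FOCS}, 2022. arXiv:2210.01104.

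\bibitem{GHKM} M.~Ghaffari, J.~Hirvonen, F.~Kuhn, and Y.~Maus. Improved distributed $\Delta$-coloring. In \emph{PODC}, 2018. arXiv:1803.03248.

\bibitem{GHKMSU} M.~Ghaffari, J.~Hirvonen, F.~Kuhn, Y.~Maus, J.~Suomela, and J.~Uitto. Improved distributed degree splitting and edge coloring. In \emph{DISC}, 2017.

\bibitem{GS} M.~Ghaffari and H.-H. Su. Distributed degree splitting, edge coloring, and orientations. In \emph{SODA}, 2017. arXiv:1608.03220.

\bibitem{NS} M.~Naor and L.~Stockmeyer. What can be computed locally? \emph{SIAM J. Comput.}, 24(6), 1995.

\bibitem{Nis} N.~Nisan. CREW PRAMs and decision trees. \emph{SIAM J. Comput.}, 20(6), 1991.

\bibitem{PR} M.~Parnas and D.~Ron. Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms. \emph{Theoretical Computer Science}, 381, 2007.

\bibitem{Peng} S.~Peng. New complexity classes in locally checkable labeling for local computation algorithms. arXiv:2607.09626, 2026.

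\bibitem{RS} W.~Rosenbaum and J.~Suomela. Seeing far vs.\ seeing wide: Volume complexity of local graph problems. In \emph{PODC}, 2020. arXiv:1907.08160.

\bibitem{Roz} V.~Rozho\v{n}. Invitation to local algorithms. arXiv:2406.19430, 2024.

\bibitem{RTVX} R.~Rubinfeld, G.~Tamir, S.~Vardi, and N.~Xie. Fast local computation algorithms. In \emph{ICS}, 2011.

\bibitem{Vui} J.~Vuillemin. A data structure for manipulating priority queues. \emph{Communications of the ACM}, 21(4), 1978.

\end{thebibliography}

\end{document}
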